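\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bE}{\mathbf E}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bS}{\mathbf S}
\newcommand{\bV}{\mathbf V}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\p}{\mathfrak p}
\newcommand{\Pp}{\mathfrak P}
\newcommand{\cyc}{{\operatorname{cyc}}}
\newcommand{\dens}{\overline{\delta}}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Mod}{Mod}
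\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Frat}{Frat}
\DeclareMathOperator{\Ex}{Ex}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title[]{Curves with maximal Galois action on their pro-$\ell$ fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A curve over a number field is \emph{$\ell$-monodromically full} if the outer Galois action on its pro-$\ell$ fundamental group is as large as the moduli space of curves allows. Hilbert's irreducibility theorem produces curves that are full at any given finite set of primes. We show that in every genus $g\geq 3$ there are curves that are full at infinitely many primes, and indeed at all primes outside a set of arbitrarily small upper density.
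\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth, projective, geometrically connected curve of genus $g\geq 2$ over a number field $K$. For a prime $\ell$, let $\Pi_\ell$ be the maximal pro-$\ell$ quotient of $\pi_1(C_{\overline K})$. The absolute Galois group $G_K$ acts on it by outer automorphisms,
\[
\rho_{C,\ell}\colon G_K\to \Out(\Pi_\ell).
\]
This action factors through the fundamental group of the moduli stack $\cM_g$ over $K$. Let $\Gamma_\ell\subseteq \Out(\Pi_\ell)$ be the image of the geometric fundamental group of $\cM_g$, that is, the closure of the image of the mapping class group. The image of $\pi_1(\cM_{g,K})$ is $\Gamma_\ell\cdot\rho_{C,\ell}(G_K)$. So the Galois action is as large as possible exactly when
\[
\rho_{C,\ell}(G_K)\supseteq \Gamma_\ell .
\]
Following Hoshi \cite{Ho1}, we then call $C$ \emph{$\ell$-monodromically full}. Let $\Ex(C)$ be the set of primes at which $C$ is not monodromically full.

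Matsumoto and Tamagawa \cite{MT} deduced the existence of monodromically full hyperbolic curves from Hilbert's irreducibility theorem. The argument applies to any \emph{finite} set of primes; see \cite[\S2]{Ho1}. They asked how the property depends on $\ell$, and in particular whether a curve that is full at one prime is full at all but finitely many. Hoshi studied this problem in genus $0$ \cite{Ho2}. In genus $g\geq 3$ a more basic question has, to our knowledge, remained open: is there \emph{any} curve over a number field that is full at infinitely many primes? This paper answers that question.

\subsection{Statement of results}
Write $\dens(S)$ for the upper natural density of a set $S$ of primes.

\begin{thm}\label{T:1}
Let $g\geq 3$ and $\varepsilon>0$. There is a curve $C$ of genus $g$ over a number field with $\dens(\Ex(C))\leq\varepsilon$. Such curves are Zariski dense in $\cM_g$.
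\end{thm}

We find these curves in one-parameter families, by setting the parameter equal to a root of unity. Let $\Mod_{g,1}$ be the mapping class group of a closed surface of genus $g$ with one marked point.

\begin{definition}
Let $B$ be a smooth, projective, geometrically connected curve over a number field $k$. A family $\cC\to B$ of smooth pointed curves of genus $g\geq 3$ is \emph{large} if the image of $\pi_1(B(\CC))\to\Mod_{g,1}$ has finite index.
\end{definition}

Large families exist in every genus $g\geq 3$; see \S\ref{SS:existence}.

\begin{thm}\label{T:2}
Let $\cC\to B$ be a large family over $k$, and let $t\colon B\to\PP^1_k$ be a finite morphism that is \'etale over $0$. For every $s\in B(\Qbar)$ such that $t(s)$ is a root of unity of order $n$, the curve $\cC_s$ over $k(s)$ satisfies
\[
\dens\big(\Ex(\cC_s)\big)\ll_{\cC,t}\frac{\log 2n}{\varphi(n)}.
\]
\end{thm}

The main point is the non-vanishing of one cohomology class. To a pointed curve $C$ over $K$ we attach in \S\ref{SS:Johnson} its \emph{Johnson class}
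\[
\kappa_\ell(C)\in H^1(G_K,V_\ell),
\]
where $V_\ell$ is a Tate twist of the primitive quotient of $\bigwedge^3H_1(C_{\overline K},\FF_\ell)$. Hain and Matsumoto \cite{HM} related the $\ell$-adic version of this class to the Ceresa cycle $C-C^-$. We show that it is usually non-zero even locally at $\ell$.

\begin{thm}\label{T:3}
In the setting of Theorem~\ref{T:2}, let $S(s)$ be the set of primes $\ell$ such that $\kappa_\ell(\cC_s)$ vanishes on the decomposition group of every prime of $k(s)$ above $\ell$. Then
\[
\dens\big(S(s)\big)\ll_{\cC,t}\frac{\log 2n}{\varphi(n)}.
\]
\end{thm}

\begin{remark}
These theorems fall short of the full problem of Matsumoto and Tamagawa. We do not show that $\Ex(C)$ is finite, or that it has density zero, for any single curve $C$. The degrees of our number fields also grow as $\varepsilon\to0$.
\end{remark}

\subsection{The Jacobian}
Much more is known about the abelianization of $\Pi_\ell$, which is the Tate module of the Jacobian. For a fibre of an abelian scheme, openness of the Galois image in the monodromy group at one prime implies openness of the adelic image \cite{Ca}. In a rational family with big monodromy, most members have the largest possible adelic image \cite{LSTX}. These results depend on finiteness theorems for isogenies of abelian varieties. For general compatible systems, Larsen \cite{La} and Huryn and Zhang \cite{HZ} obtain large images at a set of primes of density one by studying Frobenius elements.

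Neither approach reaches $\kappa_\ell(C)$. Characteristic polynomials do not detect whether an extension splits, and no analogue of the Mordell--Weil theorem is known that would bound the divisibility of the Ceresa class. One can prove non-vanishing by reduction at an auxiliary prime, of good reduction \cite{ELS} or of bad reduction \cite{CEL}. The resulting local classes have finite order, so each such computation handles finitely many $\ell$. We work instead at the prime $\ell$ itself.

\subsection{Overview of proof}
In \S\ref{S:criterion} we show that, for large $\ell$, a curve is $\ell$-monodromically full if $\kappa_\ell\neq0$ and the Galois image on its Tate module contains $\Symp_{2g}(\ZZ_\ell)$. The second condition will follow from known results.

Roots of unity are Teichm\"uller points for the Frobenius lifts $t\mapsto t^\ell$, for almost all $\ell$ at once. In \S\ref{S:Frobenius} we use this and Fontaine--Laffaille theory to turn the local vanishing of $\kappa_\ell(\cC_s)$ into the vanishing of a determinant modulo $\ell$. The determinant has degree $O(\ell)$ on $B$. It comes from a solution modulo $\ell$ of a linear differential equation that does not depend on $\ell$.

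In \S\ref{S:Pade} we prove that such a solution can satisfy prescribed linear conditions at $N$ roots of unity only for a proportion $O(\log(2N)/N)$ of the primes. Each such prime divides a certain Pad\'e determinant to a high power, while the determinant is non-zero and has small height. We apply this to the conjugates of $s$ in \S\ref{S:Johnson} and finish in \S\ref{S:proof}.

Comparing Pad\'e approximations with solutions modulo primes is an idea of D.~and G.~Chudnovsky \cite{CC}; see also \cite{An}. Our zero estimate is a simple case of Shidlovskii's lemma at several points \cite{BB}. For a single prime, Heath-Brown \cite{HB} used a differential equation to bound the number of zeros of the truncated logarithm, which is the simplest function of the kind considered here.

\subsection*{Notation and conventions}
Number fields lie in $\Qbar\subseteq\CC$, and $k^\cyc$ is the field generated over $k$ by all roots of unity. The Frattini subgroup of a profinite group $G$ is $\Frat(G)$. The height of a tuple $(a_i)$ in a number field $L$ is $\sum_v d_v\log\max_i\{1,|a_i|_v\}$, where $d_v=[L_v:\QQ_v]/[L:\QQ]$ and $|\cdot|_v$ extends a standard absolute value of $\QQ$.

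``Almost all'' means all but finitely many. Varieties, bundles and maps over $k$ are spread out over $\OO_k[1/b]$ for a sufficiently divisible integer $b$, and a subscript $\p$ denotes reduction modulo $\p$. The absolute Frobenius morphism is $\Fr$. Throughout, $g\geq3$.

\section{Criterion for monodromic fullness}\label{S:criterion}

\subsection{The Johnson class}\label{SS:Johnson}
Let $(C,x)$ be a pointed curve. Let $\Sigma\subseteq C\times C$ be the union of the diagonal, $x\times C$ and $C\times x$, and let $Y$ be its complement. Blowing up $(x,x)$ gives a compactification of $Y$ whose boundary has normal crossings. Put
\[
H=H^1(C)(1),\qquad A=H^2(Y)(2),\qquad V=\big({\textstyle\bigwedge^3}H/(\omega\wedge H)\big)(-1),
\]
where $\omega$ is the symplectic tensor. Restriction from $C\times C$ and the residue along the diagonal give an exact sequence
\begin{equation}\label{E:A}
0\to H^{\otimes2}/\omega\to A\to H\to0 .
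\end{equation}
Indeed, $A=H_2(C\times C,\Sigma)$ by duality, and \eqref{E:A} comes from the homology sequence of this pair. Apply $\Hom(H,-)$ to \eqref{E:A}, pull back along the identity of $H$, and push out along the wedge product
\[
\Hom(H,H^{\otimes2}/\omega)=\big(H\otimes (H^{\otimes2}/\omega)\big)(-1)\to V .
\]
We obtain an extension
\begin{equation}\label{E:E}
0\to V\to E\to \mathbf 1\to0 .
\end{equation}
The construction works in families, and in singular, \'etale and de Rham cohomology. We write $V_\ell$ and $E_\ell$ for the \'etale versions with coefficients in $\FF_\ell$. The Johnson class $\kappa_\ell(C)$ is the class of $E_\ell$.

We recall Johnson's theorems \cite{J1,J2}. Let $T_g\subseteq\Mod_g$ and $T_{g,1}\subseteq\Mod_{g,1}$ be the Torelli groups. The action of $T_{g,1}$ on the two-step nilpotent quotient of $\pi_1(C(\CC),x)$ defines a homomorphism
\[
\tau\colon T_{g,1}\to\Hom\big(H,{\textstyle\bigwedge^2}H/\omega\big)
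\]
whose image is the natural copy of $\bigwedge^3H$. It sends the kernel of $T_{g,1}\to T_g$ into $\omega\wedge H$, and it induces an equivariant isomorphism $T_g^{\mathrm{ab}}\otimes\ZZ[1/2]\cong V\otimes\ZZ[1/2]$.

\begin{lemma}\label{L:monodromy}
The action of $\Mod_{g,1}$ on the singular version of $E$ factors through $\Mod_g$. The image of any subgroup of finite index has Zariski closure $V\rtimes\Symp_{2g}$.
\end{lemma}
\begin{proof}
Let $I$ be the augmentation ideal of $\QQ[\pi_1(C(\CC),x)]$. A theorem of Beilinson \cite[Proposition~3.4]{DG} gives a natural isomorphism $H_2(C\times C,\Sigma;\QQ)\cong I/I^3$. The composition factors $H$, $\operatorname{Sym}^2H$ and $\bigwedge^2H/\omega$ are absolutely irreducible and pairwise non-isomorphic. So this isomorphism carries the subobject in \eqref{E:A} to $I^2/I^3$, and is a non-zero scalar on each factor.

An element $\gamma\in T_{g,1}$ acts on $I/I^3$ as $1+\tau(\gamma)$. It therefore acts on $E$ as translation by a fixed non-zero multiple of the image of $\tau(\gamma)$ in $V$. Both assertions follow from Johnson's theorems and the Zariski density of finite index subgroups of $\Symp_{2g}(\ZZ)$.
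\end{proof}

\subsection{The criterion}
The next statement is an integral version of a criterion for Zariski density in \cite{HM}.

\begin{prop}\label{P:criterion}
The following holds for all primes $\ell$ that are large enough in terms of $g$. Let $C$ be a pointed curve of genus $g$ over a number field $K$, and suppose that
\begin{enumerate}
\item[(a)] the image of $G_K$ on the $\ell$-adic Tate module of its Jacobian contains $\Symp_{2g}(\ZZ_\ell)$,
\item[(b)] $\kappa_\ell(C)\neq0$.
\end{enumerate}
Then $C$ is $\ell$-monodromically full.
\end{prop}
\begin{proof}
Let $\mathcal G$ be the image of $\pi_1(\cM_{g,1,K})$ in $\Out(\Pi_\ell)\times\GL(E_\ell)$. Let $\Gamma\subseteq\mathcal G$ be the image of the geometric fundamental group, and $G\subseteq\mathcal G$ the image of $G_K$ given by $C$. It suffices to prove that $G_1:=G\cap\Gamma$ equals $\Gamma$.

The kernel $P$ of $\mathcal G\to\GSp_{2g}(\ZZ_\ell)$ is a pro-$\ell$ group, since it acts trivially on $\Pi_\ell^{\mathrm{ab}}$ and unipotently on $E_\ell$. As $\Gamma$ maps onto $\Symp_{2g}(\ZZ_\ell)$, the quotient $\mathcal G/\Gamma P$ is abelian. Hence $\mathcal G/\Gamma$ and $G/G_1$ are prosolvable. The group $\Symp_{2g}(\ZZ_\ell)$ is perfect, so (a) implies that $G_1$ maps onto it.

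Let $T\subseteq\Gamma\cap P$ be the closure of the image of the Torelli group. By the congruence subgroup property \cite{BMS}, $\Gamma/T$ is a quotient of $\prod_p\Symp_{2g}(\ZZ_p)$. The factors with $p\neq\ell$ are perfect and map into the pro-$\ell$ group $(\Gamma\cap P)/T$, so they have trivial image. Thus $\Gamma/T=\Symp_{2g}(\ZZ_\ell)$, and it remains to prove that $T\subseteq G_1$.

By (b), the class of $E_\ell$ in $H^1(G,V_\ell)$ is non-zero. Lemma~\ref{L:irreducible} gives $V_\ell^{G_1}=0$ and $H^1(\Symp_{2g}(\ZZ_\ell),V_\ell)=0$. Applying the inflation-restriction sequence twice, we see that the class remains non-zero on $G_1\cap T$. The group $T$ acts on $E_\ell$ through a homomorphism $T\to V_\ell$, which is trivial on $\Frat(T)$. So $G_1\cap T$ has non-zero image in $T/\Frat(T)$, and this image is stable under $\Symp_{2g}(\ZZ_\ell)$.

By Lemma~\ref{L:monodromy} and Johnson's theorems, $T/\Frat(T)$ is a quotient of $T_g^{\mathrm{ab}}\otimes\FF_\ell\cong V_\ell$. This module is irreducible by Lemma~\ref{L:irreducible}. Hence $G_1\cap T$ maps onto $T/\Frat(T)$, and $G_1\cap T=T$.
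\end{proof}

\section{Frobenius modulo $\ell$}\label{S:Frobenius}

Fix $\cC\to B$ and $t$ as in Theorem~\ref{T:2}. In proving Theorems~\ref{T:2} and~\ref{T:3} we may replace $k$ by a fixed finite extension, since this can only enlarge $\Ex(\cC_s)$ and $S(s)$. We may also discard finitely many $s$, by increasing the implied constants.

\subsection{Coordinates}\label{SS:coordinates}
Let $\bH=\ZZ^{2g}=\bH^0\oplus\bH^{-1}$ be the standard symplectic lattice, written as a sum of two Lagrangians. The lattice $\bV=\bigwedge^3\bH/(\omega\wedge\bH)$ is graded: for $-2\leq i\leq1$, let $\bV^i$ be the image of $\bigwedge^{i+2}\bH^0\otimes\bigwedge^{1-i}\bH^{-1}$. Put $\bE=\bV\oplus\ZZ e$, with $e$ in degree $0$, and $\Fil^i\bE=\bigoplus_{j\geq i}\bE^j$. The group scheme $\bG=\bV\rtimes\Symp_{2g}$ acts on $\bE$ by
\[
(v,\gamma)\cdot(v'+ae)=\gamma v'+a(e+v).
\]

Write $2r$ for the rank of $\bV$. Then $\Fil^0\bE$ has rank $r+1$, and $\bE^1$ has rank $\binom g3\geq1$. We fix the following objects:
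\begin{itemize}
\item a generator $w$ of $\bigwedge^{r+1}\Fil^0\bE$;
\item the saturated sublattice $\bZ\subseteq\bigwedge^{r+1}\bE$ whose rational span is that of $\bG(\QQ)w$;
\item a direct summand $\bS\subseteq\bE$ of rank $r$ with $\bE^0\subseteq\bS\subseteq\Fil^0\bE$.
\end{itemize}
The existence of $\bS$ uses $g\geq3$. Since $\bG$ is flat over $\ZZ$ and $\bG(\QQ)$ is Zariski dense, $\bZ$ is stable under the group scheme $\bG$.

Let $\cH$, $\cV$ and $\cE$ be the de Rham versions of $H$, $V$ and $E$ for our family. They are vector bundles on $B$, with a connection $\nabla$ and a Hodge filtration. Let $\theta\colon\gr^i\cE\to\gr^{i-1}\cE\otimes\Omega^1_B$ be the map induced by $\nabla$.

Choose a non-zero $q\in k[t]$ with $q(0)=0$, and put $U_0=\operatorname{Spec}k[t,1/q]$ and $U=t^{-1}(U_0)$. For suitable $q$, the map $U\to U_0$ is \'etale, $\cH|_U$ has a symplectic basis adapted to its filtration, and $1$ lifts to a section $e$ of $\Fil^0\cE|_U$. These choices identify $\cE|_U$ with $\bE\otimes\OO_U$ as a filtered bundle, and the connection matrix lies in the Lie algebra of $\bG$. In particular, $\bigwedge^{2r+1}\cE|_U$ is the trivial connection. By Lemma~\ref{L:monodromy}, the monodromy group at any point of $U(\CC)$ is a Zariski dense subgroup of $\bG(\CC)$. We put $D=\nabla(t\,d/dt)$.

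\subsection{Fontaine--Laffaille theory}
Let $\p$ be a prime of $k$ above $\ell$, with completed valuation ring $\OO_\p$. By a \emph{Frobenius lift} $F$ we mean a lift of $\Fr$ to an affine open part of the formal completion of the model of $B$ over $\OO_\p$. Two lifts determine a linear map $h_{F,F'}\colon\Fr^*\Omega^1\to\OO$ on the special fibre, given by $df\mapsto(F^*f-F'^*f)/\ell$.

\begin{thm}[Fontaine--Laffaille, Faltings]\label{T:FL}
For almost all $\p$, each Frobenius lift $F$ determines an isomorphism $\Phi_F\colon\Fr^*\gr\cE_\p\to\cE_\p$ over its domain, with the following properties.
\begin{enumerate}
\item[(i)] For a section $m$ of $\gr\cE_\p$, we have $\nabla\big(\Phi_F(\Fr^*m)\big)=(\Phi_F\otimes dF/\ell)\big(\Fr^*\theta(m)\big)$.
\item[(ii)] $\Phi_F=\Phi_{F'}\circ\exp\big(h_{F,F'}(\Fr^*\theta)\big)$.
\item[(iii)] $\Phi_F$ maps $\Fr^*\gr\cV_\p$ onto $\cV_\p$. Up to a scalar, this map is induced by a symplectic similitude $\Fr^*\gr\cH_\p\to\cH_\p$.
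\item[(iv)] Let $\OO'$ be a finite unramified extension of $\OO_\p$, with Frobenius $\sigma$, and let $s$ be an $\OO'$-point with $F\circ s=s\circ\sigma$. If $\kappa_\ell(\cC_s)$ vanishes over $\OO'[1/\ell]$, then
\[
\Phi_F(\Fr^*\gr^0\cE_\p)\cap\Fil^0\cE_\p\neq0
\]
in the fibre at the reduction of $s$.
\end{enumerate}
\end{thm}
\begin{proof}
We use the following results of \cite{FL} and \cite[Theorems~2.3, 2.6, 5.3 and~6.2]{Fa}. Consider a smooth proper family with a relative normal crossings divisor, and take $\ell$ large compared with its dimension. Its logarithmic de Rham cohomology modulo $\ell$ is an object of the abelian category $\mathcal{MF}^\nabla$, and the associated local system is the \'etale cohomology of the complement of the divisor. (We use the covariant normalization.) For filtrations of length at most $\ell-2$, the functor to local systems is exact and fully faithful, also over a point, and it respects tensor operations and specialization.

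Apply this to $\cC$, to $\cC\times_B\cC$, and to the family of surfaces $Y$. The construction of \S\ref{SS:Johnson} uses only functorial maps and tensor operations of bounded size. It therefore makes $\cE_\p$ an object of $\mathcal{MF}^\nabla$, up to a Tate twist, with local system $E_\ell$. Modulo $\ell$, the divided Frobenius $\varphi^i$ on $\Fil^i$ vanishes on $\Fil^{i+1}$, and $\Phi_F$ is the sum of the induced maps on the $\gr^i$.

Property (i) is part of the definition of $\mathcal{MF}^\nabla$, and (ii) is Taylor's formula for a change of lift. Property (iii) holds because $\cV$ is built from $\cH$ and Frobenius respects the cup product. In (iv), the fibre of $\Phi_F$ at $s$ defines the Fontaine--Laffaille module of $E_\ell(\cC_s)$. By full faithfulness, a splitting of \eqref{E:E} gives a non-zero $m\in\Fil^0$ with $\varphi^0(m)=m$. This vector lies in the stated intersection.
\end{proof}

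\subsection{A determinant of degree $O(\ell)$}

\begin{prop}\label{P:section}
There is a constant $c_0$, depending only on $\cC$, $t$ and the choices above, with the following property. For almost all $\p$, there is a section $u$ of $\bigwedge^r\cE$ over $U_\p$ such that:
\begin{enumerate}
\item[(a)] $D^{3r+1}u=0$.
\item[(b)] The coordinates of $u$ in $\bigwedge^r\bE$ have poles of order at most $c_0\ell$ on $B_\p$.
\item[(c)] $u\wedge z\neq0$ for some $z\in\bZ$.
\item[(d)] Let $\OO'$ be a finite unramified extension of $\OO_\p$, and let $s\in U(\OO')$ be such that $t(s)$ is a root of unity of order prime to $\ell$. If $\kappa_\ell(\cC_s)$ vanishes over $\OO'[1/\ell]$, then $u\wedge w$ vanishes at the reduction of $s$.
\end{enumerate}
\end{prop}
\begin{proof}
Since $t$ is \'etale on $U$, there is a unique Frobenius lift $F$ over $U_\p$ with $F^*t=t^\ell$. Using our coordinates, view $\Phi=\Phi_F$ as an automorphism of $\bE\otimes\OO_{U_\p}$. Let $\alpha$ generate $\bigwedge^r\bS$, and put $u=\Phi(\alpha)$.

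(a) Let $\Theta=\Fr^*\theta(t\,d/dt)$. This matrix lowers degrees by one, and its entries are $\ell$-th powers. Let it act on $\bigwedge^r\bE$ as a derivation. Since $dF/\ell$ sends $dt/t$ to $dt/t$, Theorem~\ref{T:FL}(i) gives $D^ju=\Phi(\Theta^j\alpha)$ for all $j$. The degrees occurring in $\bigwedge^r\bE$ lie in $[-2r,r]$, so $\Theta^{3r+1}\alpha=0$.

(b) We may assume that the points of $B-U$ are $k$-rational. For each such point $b$, choose an affine neighbourhood with an \'etale coordinate $z$ vanishing at $b$ and a basis of $\cE$ adapted to the filtration. We can arrange that $t=z^af$ there, with $a\in\ZZ$ and $f$ a unit. These choices are independent of $\p$.

Let $F'$ be the lift near $b$ with $F'^*z=z^\ell$. The matrix of $\Phi_{F'}$ in the chosen basis is regular at $b$. So is the function
\[
\eta=h_{F,F'}(dt/t)=\frac1\ell\Big(1-\frac{F'^*f}{f^\ell}\Big).
\]
By Theorem~\ref{T:FL}(ii), $\Phi=\Phi_{F'}\circ\sum_{j=0}^3\eta^j\Theta^j/j!$. The entries of $\theta(t\,d/dt)$, and of the matrices relating the two bases, are fixed rational functions on $B$. Their poles have bounded order modulo almost all $\p$, and $\Fr^*$ multiplies these orders by $\ell$. This proves (b).

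(c) Evaluate at a geometric point of $U_\p$, with residue field $\Omega$. By Theorem~\ref{T:FL}(iii) and Lemma~\ref{L:transverse}, there is a $\beta\in\bG(\Omega)$ with $u\wedge\beta w\neq0$. Since $\beta w\in\bZ\otimes\Omega$, this proves (c).

(d) We have $\sigma(t(s))=t(s)^\ell$. As $t$ is \'etale, it follows that $F\circ s=s\circ\sigma$. By Theorem~\ref{T:FL}(iv) and the inclusion $\bE^0\subseteq\bS$, the subspaces $\Phi(\bS)$ and $\Fil^0\bE$ have non-zero intersection at the reduction of $s$. Thus $u\wedge w$ vanishes there.
\end{proof}

\section{Differential equations modulo primes}\label{S:Pade}

This section is independent of the previous ones. Let $k$ be a number field, let $q\in k[t]$ be non-zero, and let $M$ be an $R\times R$ matrix such that $qM$ has entries in $k[t]$. Consider the system
\begin{equation}\label{E:ODE}
y'=My .
\end{equation}
Define polynomial matrices $Q_j$ by $Q_0=I$ and
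\begin{equation}\label{E:recursion}
(j+1)Q_{j+1}=qQ_j'-jq'Q_j+Q_j\cdot qM .
\end{equation}
Every solution of \eqref{E:ODE} satisfies $y^{(j)}/j!=q^{-j}Q_jy$. We assume \emph{Galochkin's condition}: the coefficients of $Q_0,\dots,Q_m$ have a common denominator in $\ZZ$ of size $e^{O(m)}$.

Let $\zeta_1,\dots,\zeta_N$ be distinct roots of unity with $q(\zeta_i)\neq0$. For each $i$, let $y_i\in\Qbar[[t-\zeta_i]]^R$ be a solution of \eqref{E:ODE} whose coordinates are linearly independent over $\Qbar(t)$. Let $L\supseteq k$ be a number field containing the $\zeta_i$ and the coordinates of the $y_i(\zeta_i)$. Fix $c\geq1$.

\begin{definition}
A prime $\ell$ is \emph{degenerate} if, for every prime $\Pp$ of $L$ above $\ell$, there is a non-zero row vector $\lambda\in\FF_\Pp[t]^R$ of degree at most $c\ell$ such that
\[
\lambda'+\lambda M=0\qquad\text{and}\qquad\lambda(\zeta_i)\,y_i(\zeta_i)=0\quad\text{for all }i .
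\]
We ignore the finitely many $\ell$ for which the data cannot be reduced.
\end{definition}

\begin{prop}\label{P:Pade}
The set of degenerate primes has upper density $\ll_{M,q,c}\log(2N)/N$. The implied constant does not depend on the $\zeta_i$, the $y_i$ or $L$.
\end{prop}

\subsection{A zero estimate}
Let $c_1$ bound the degrees of $q$ and of the entries of $qM$.

\begin{lemma}\label{L:zero}
Let $P\in\Qbar[t]^R$ be a non-zero row vector of degree less than $d$. If $Py_i$ vanishes to order at least $m\geq R$ at $\zeta_i$ for every $i$, then $N(m-R)\leq Rd+c_1R^2$.
\end{lemma}
\begin{proof}
Put $P_0=P$ and $P_{j+1}=q(P_j'+P_jM)$. Then $\deg P_j\leq d+c_1j$, and $P_jy_i=(q\,d/dt)^j(Py_i)$ vanishes to order at least $m-j$. Let $\mathcal N$ be the $\Qbar(t)$-span of the $P_j$, and let $a\leq R$ be its dimension. The vectors $P_0,\dots,P_{a-1}$ form a basis, so
\[
W=P_0\wedge\dots\wedge P_{a-1}
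\]
is a non-zero polynomial vector of degree at most $Rd+c_1R^2$.

Let $\mathcal N_i$ be the completion of the module of vectors in $\mathcal N$ that are regular at $\zeta_i$. It is stable under $X\mapsto X'+XM$. Hence $\mathcal N_iy_i$ is an ideal of $\Qbar[[t-\zeta_i]]$ that is stable under differentiation. It contains $Py_i\neq0$, so it is the unit ideal. Choose a basis $X_1,\dots,X_a$ of $\mathcal N_i$ with $X_1y_i=1$ and $X_jy_i=0$ for $j>1$. The first coordinate of $P_j$ in this basis is $P_jy_i$. Therefore $W$ vanishes to order at least $m-R$ at $\zeta_i$. The lemma follows by counting the zeros of a non-zero coordinate of $W$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:Pade}}
Let $m$ be an integer that is large in terms of all the data, and let $d$ be the largest integer with $Rd+c_1R^2<N(m-R)$. Then $d\leq Nm$, and $d\sim Nm/R$ as $m\to\infty$.

Consider the linear map $\Psi$ that sends a row vector $P\in L[t]^R$ of degree less than $d$ to the coefficients of $(t-\zeta_i)^j$ in $Py_i$, for $1\leq i\leq N$ and $0\leq j<m$. It is injective by Lemma~\ref{L:zero}. So its matrix in the monomial basis has a non-zero minor $\Delta$ of size $Rd$.

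We first bound the heights of the rows. The entries of the row $(i,j)$ are the coordinates of the vectors
\begin{equation}\label{E:row}
\sum_{b=0}^j\binom a{j-b}\,\zeta_i^{\,a-j+b}\,q(\zeta_i)^{-b}\,Q_b(\zeta_i)\,y_i(\zeta_i),\qquad 0\leq a<d .
\end{equation}
By \eqref{E:recursion}, $Q_b$ has degree $O(b)$, and its coefficients have size $e^{O(b)}$ at every archimedean place. Since $\zeta_i$ is a root of unity, Galochkin's condition shows that the tuple $(Q_b(\zeta_i))_{b<m}$ has height $O(m)$. Similarly, $q(\zeta_i)^{-1}$ has height $O(1)$. These constants depend only on $M$ and $q$. The binomial coefficients in \eqref{E:row} are at most
\[
N^m(1+1/N)^d\leq(eN)^m .
\]
The height of $y_i(\zeta_i)$ does not depend on $m$. So for large $m$, every row has height at most $c_2m\log(2N)$, where $c_2$ depends only on $M$ and $q$.

Now let $\ell$ be a degenerate prime with $m<\ell\leq d/(2c)$, and let $\Pp$ lie above $\ell$. As $m$ is large, $\Pp$ is unramified, the $q(\zeta_i)$ are units at $\Pp$, and $q$, $qM$ and the $y_i(\zeta_i)$ are integral at $\Pp$. Since $\ell>m$, the Taylor coefficients of the $y_i$ of order at most $m$ are integral at $\Pp$. Let $\lambda$ be as in the definition. Modulo $\Pp$, the truncated series $\lambda y_i$ has zero constant term, and its derivative is $(\lambda'+\lambda M)y_i=0$. Using $\ell>m$ again, we get
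\[
\lambda y_i\equiv0\pmod{(t-\zeta_i)^m}.
\]
Thus the vectors $t^a\lambda$ with $0\leq a<d-\deg\lambda$ lie in the kernel of $\Psi$ modulo $\Pp$. They are linearly independent, and there are at least $d/2$ of them. Hence $|\Delta|_\Pp\leq\ell^{-d/2}$ for every $\Pp$ above $\ell$.

Apply the product formula to $\Delta$, bounding it at all other places by the sizes of its rows. This gives
\[
\frac d2\sum_{\substack{m<\ell\leq d/(2c)\\ \ell\text{ degenerate}}}\log\ell\ \leq\ \log\big((Rd)!\big)+Rd\cdot c_2m\log(2N).
\]
The primes $\ell\leq m$ contribute $O(m)$ to $\sum\log\ell$, by Chebyshev's bound. So for large $m$, the sum of $\log\ell$ over all degenerate $\ell\leq d/(2c)$ is $\ll_{M,q}m\log(2N)$.

Given a large $X$, take the least $m$ with $d/(2c)\geq X$. Then $m\sim2cRX/N$, and therefore
\[
\limsup_{X\to\infty}\frac1X\sum_{\substack{\ell\leq X\\ \ell\text{ degenerate}}}\log\ell\ \ll_{M,q,c}\ \frac{\log 2N}{N}.
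\]
The proposition follows by partial summation and the prime number theorem. \qed

\section{The Johnson class is non-zero for most primes}\label{S:Johnson}

We return to the notation of \S\ref{S:Frobenius}.

\subsection{The differential equation}
The subbundle $\cZ=\bZ\otimes\OO_U$ of $\bigwedge^{r+1}\cE|_U$ is stable under $D$. Give $\cW=\cZ^{3r+1}$ the connection
\[
D(z_0,\dots,z_{3r})=(Dz_0,\ Dz_1-z_0,\ \dots,\ Dz_{3r}-z_{3r-1}).
\]
This is the tensor product of $\cZ$ with the unipotent connection satisfied by the powers of $\log t$. Fix a basis of the free $k[t,1/q]$-module $t_*\cW$. After replacing $q$ by a power, its horizontal sections are the solutions of a system \eqref{E:ODE}.

This system satisfies Galochkin's condition. Indeed, by a theorem of Andr\'e \cite[Chapter~IV and the appendix to Chapter~V]{An}, the condition holds for every iterated extension of subquotients of Gauss--Manin connections of smooth proper families. The connection $t_*\cW$ has this form, for the fibre powers of $\cC|_U\to U$ viewed as families over $U_0$.

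For $\zeta\in U_0(\Qbar)$, the fibre of $t_*\cW$ at $\zeta$ is $\bigoplus_{t(s)=\zeta}\cW_s$. For $s$ above $\zeta$, let $y_s$ be the formal solution whose initial value is $(w,0,\dots,0)$ in $\cW_s$ and zero in the other summands.

\begin{lemma}\label{L:independent}
The coordinates of $y_s$ are linearly independent over $\Qbar(t)$.
\end{lemma}
\begin{proof}
A linear relation would persist under analytic continuation. So it suffices to show that the monodromy translates of the initial value span the fibre.

The monodromy of $\cW$ at $s$ acts through $\bG(\CC)\times\CC$, where the second factor translates $\log t$. Its projection to $\bG(\CC)$ is Zariski dense. A small loop around a zero of $t$ acts trivially on $\cE$, because $\cE$ is a connection on all of $B$, and it translates $\log t$ non-trivially. The monodromy group is therefore Zariski dense in the product.

The orbit of $(w,0,\dots,0)$ under the product consists of the vectors $(\beta w\cdot a^j/j!)_{j}$, with $\beta\in\bG(\CC)$ and $a\in\CC$. These span $\cW_s$, by the definition of $\bZ$. Since $U(\CC)$ is connected, the translates of $\cW_s$ under $\pi_1(U_0(\CC))$ span the whole fibre.
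\end{proof}

\subsection{Proof of Theorem~\ref{T:3}}
Let $\p$ and $u$ be as in Proposition~\ref{P:section}. Define a linear form on $\cW_\p$, with values in $\bigwedge^{2r+1}\cE_\p=\OO_{U_\p}$, by
\[
\mu(z_0,\dots,z_{3r})=\sum_{j=0}^{3r}(-1)^j\,D^ju\wedge z_j .
\]
The sum $t\frac{d}{dt}\mu(z)-\mu(Dz)$ telescopes to $\pm D^{3r+1}u\wedge z_{3r}$. So $\mu$ is horizontal by Proposition~\ref{P:section}(a). It is non-zero by (c).

Compose $\mu$ with the trace of the finite \'etale map $U_\p\to U_{0,\p}$. We obtain a non-zero horizontal linear form on $t_*\cW_\p$. By (b), its coordinates in our fixed basis are rational functions of $t$ whose poles lie at infinity and at the zeros of $q$, and have order $O(\ell)$. Multiplying by a bounded power of $q^\ell$, which has zero derivative, gives a row vector $\lambda_\p$ of polynomials with
\[
\lambda_\p\neq0,\qquad\lambda_\p'+\lambda_\p M=0,\qquad\deg\lambda_\p\leq c\ell .
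\]
The constant $c$ is independent of $\p$, and no point $s$ has been chosen so far.

Now let $s\in U(\Qbar)$ be such that $\zeta=t(s)$ is a root of unity of order $n$. Let $\zeta_1,\dots,\zeta_N$ be the conjugates of $\zeta$ over $k$, so that $\varphi(n)/[k:\QQ]\leq N\leq n$. Choose a $k$-conjugate $s_i$ of $s$ above each $\zeta_i$, and put $y_i=y_{s_i}$. Let $L$ be a finite extension of $k$ over which all the points above the $\zeta_i$ are defined. By Lemma~\ref{L:independent}, we are in the setting of \S\ref{S:Pade}.

Let $\ell\in S(s)$ be large, and let $\Pp$ be a prime of $L$ above $\ell$, lying over the prime $\p$ of $k$. The set $S(s)$ is unchanged when $s$ is replaced by a $k$-conjugate. Hence $\kappa_\ell(\cC_{s_i})$ vanishes over $L_\Pp$ for every $i$. By Proposition~\ref{P:section}(d), $u\wedge w$ vanishes at the reduction of each $s_i$. But $\lambda_\p(\zeta_i)y_i(\zeta_i)$ is a multiple of $(u\wedge w)(s_i)$ modulo $\Pp$.

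So almost all primes in $S(s)$ are degenerate, and Proposition~\ref{P:Pade} gives
\[
\dens(S(s))\ll_{\cC,t}\frac{\log 2N}{N}\ll_{\cC,t}\frac{\log 2n}{\varphi(n)}.
\]
This proves the theorem. \qed

\section{Monodromically full curves}\label{S:proof}

\subsection{Proof of Theorem~\ref{T:2}}
It remains to check condition (a) of Proposition~\ref{P:criterion}. We use two known results.

\begin{thm}[Dvornicich--Zannier {\cite[Corollary~1]{DZ}}]\label{T:DZ}
Let $f\in k^\cyc[T,X]$ have positive degree in $X$, and suppose that $f(T^m,X)$ is irreducible over $k^\cyc$ for every $m\geq1$. Then $f(\zeta,X)$ is irreducible over $k^\cyc$ for almost all roots of unity $\zeta$.
\end{thm}

\begin{thm}[Cadoret \cite{Ca}]\label{T:Cadoret}
Consider an abelian scheme over a smooth, geometrically connected variety $B$ over a number field, and a closed point $s\in B$. Suppose that for one prime $p$, the image of $G_{k(s)}$ on the $p$-adic Tate module is open in the image of $\pi_1(B)$. Then the same is true for the adelic Tate module.
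\end{thm}

\begin{lemma}\label{L:Jacobian}
For almost all $s$ such that $t(s)$ is a root of unity, the Galois image on the $\ell$-adic Tate module of the Jacobian of $\cC_s$ contains $\Symp_{2g}(\ZZ_\ell)$ for almost all $\ell$.
\end{lemma}
\begin{proof}
Since the family is large, its geometric $2$-adic monodromy group $G$ is open in $\Symp_{2g}(\ZZ_2)$. After a finite extension of $k$, it is also the image of $\pi_1(B_{k^\cyc})$. The subgroup $\Frat(G)$ is open \cite[\S10.6]{Se}. Let $B'\to B_{k^\cyc}$ be the corresponding \'etale cover with group $G/\Frat(G)$; it is geometrically connected.

Let $f(t,X)\in k^\cyc[t,X]$ be the minimal polynomial of an integral generator of the function field of $B'$ over $k^\cyc(t)$. The map $B'\to\PP^1$ is \'etale over $0$, whereas $T\mapsto T^m$ is totally ramified there. So $f(T^m,X)$ is irreducible for every $m$. By Theorem~\ref{T:DZ}, the fibre of $B'$ over almost every root of unity is a single closed point.

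For $s$ above such a root of unity, the absolute Galois group of $k^\cyc(s)$ maps onto $G/\Frat(G)$, and hence onto $G$. The similitude character is cyclotomic, so the image of $G_{k(s)}$ is open in $\GSp_{2g}(\ZZ_2)$. The adelic image of $\pi_1(B)$ contains an open subgroup of $\Symp_{2g}(\widehat\ZZ)$. By Theorem~\ref{T:Cadoret}, so does the image of $G_{k(s)}$.
\end{proof}

Take $s$ as in Lemma~\ref{L:Jacobian}. By Proposition~\ref{P:criterion}, we have $\kappa_\ell(\cC_s)=0$ for almost all $\ell\in\Ex(\cC_s)$. These primes lie in $S(s)$, so Theorem~\ref{T:2} follows from Theorem~\ref{T:3}. \qed

\subsection{Proof of Theorem~\ref{T:1}}\label{SS:existence}
We use the classical construction of complete curves in moduli space. Let $X$ be the moduli space over $\Qbar$ of curves of genus $g$ with a symplectic level $3$ structure. It is smooth, connected and quasi-projective, and its fundamental group has finite index in $\Mod_g$. Since $g\geq3$, it has a projective compactification whose boundary has codimension at least $2$, obtained from the Satake compactification; see \cite[Chapter~2]{HaMo}.

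Let $Z$ be a proper closed subset of $\cM_g$. A general linear section of dimension one of this compactification is a smooth projective curve $B_0\subseteq X$ that does not map into $Z$. By the Lefschetz theorem for quasi-projective varieties \cite[Part~II, \S5.1]{GM}, the map $\pi_1(B_0(\CC))\to\pi_1(X(\CC))$ is surjective. These properties hold on a non-empty Zariski open set of linear sections, so we may take $B_0$ defined over $\Qbar$.

The universal curve over $B_0$ is a smooth projective surface $S$. The image of $\pi_1(S(\CC))$ in $\Mod_{g,1}$ contains the kernel of $\Mod_{g,1}\to\Mod_g$, and so it has finite index. Let $B$ be a smooth hyperplane section of $S$ over $\Qbar$. Then $\pi_1(B(\CC))$ maps onto $\pi_1(S(\CC))$. Hence the family of pointed curves over $B$ is large, over any number field of definition.

Choose a finite morphism $t\colon B\to\PP^1$ that is \'etale over $0$. By Theorem~\ref{T:2}, we have $\dens(\Ex(\cC_s))\leq\varepsilon$ whenever $t(s)$ is a root of unity of sufficiently large order. There are infinitely many such $s$, and only finitely many points of $B$ map into $Z$. \qed

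\appendix
\section{Linear algebra for $\bigwedge^3$}

We use the notation of \S\ref{SS:coordinates}.

\begin{lemma}\label{L:irreducible}
For almost all $\ell$, the $\Symp_{2g}(\ZZ_\ell)$-module $\bV\otimes\FF_\ell$ is irreducible, and all of its cohomology groups vanish.
\end{lemma}
\begin{proof}
The space $\bV\otimes\QQ$ is the third fundamental representation of $\Symp_{2g}$, so it is absolutely irreducible under the Zariski dense subgroup $\Symp_{2g}(\ZZ)$. By Burnside's theorem, this subgroup spans a sublattice of finite index in $\operatorname{End}(\bV)$. Irreducibility follows for every $\ell$ prime to the index. The central element $-I$ acts by $-1$ on the module and trivially on its cohomology, which therefore vanishes for odd $\ell$.
\end{proof}

\begin{lemma}\label{L:transverse}
Let $\Omega$ be an algebraically closed field, and extend all scalars to $\Omega$. Let $\Phi$ be an automorphism of $\bE$ that preserves $\bV$ and acts on it as a scalar multiple of an element of $\GSp_{2g}(\Omega)$. Then there is a $\beta\in\bG(\Omega)$ such that
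\[
\bE=\Phi(\bS)\oplus\beta(\Fil^0\bE).
\]
\end{lemma}
\begin{proof}
Since $\Omega$ is algebraically closed, $\Phi$ acts on $\bV$ as a scalar multiple of some $\gamma\in\Symp_{2g}(\Omega)$. Let $\iota\in\Symp_{2g}(\Omega)$ interchange $\bH^0$ and $\bH^{-1}$. Then $\iota$ carries $\Fil^0\bV=\bV^0\oplus\bV^1$ to $\bV^{-1}\oplus\bV^{-2}$, and hence
\[
\bV=\Phi(\Fil^0\bV)\oplus\gamma\iota(\Fil^0\bV).
\]
The space $\bS\cap\bV$ is a hyperplane in $\Fil^0\bV$. So $J=\Phi(\bS\cap\bV)\oplus\gamma\iota(\Fil^0\bV)$ is a hyperplane in $\bV$, and $J\oplus\Omega\,\Phi(e)$ is a hyperplane in $\bE$.

The vectors $e+v$ with $v\in\bV$ span $\bE$, so one of them lies outside this last hyperplane. For such a $v$, the element $\beta=(v,\gamma\iota)$ has the required property.
\end{proof}

\end{document}
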